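# Exact lifespan for the compressible Euler system with critical time-dependent damping and arbitrary vorticity in $\mathbb R^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small, smooth, compactly supported perturbations of a constant state for the two-dimensional compressible Euler system with damping $\mu/(1+t)$. No assumption is made on the vorticity. For $0\le\mu\le1$, which includes the undamped system, we determine the limit of the rescaled lifespan in terms of a radiation field. For $\mu>1$ we prove global existence. The lower bound rests on an energy estimate for material derivatives that uses only the $L^1\cap L^\infty$ norm of the vorticity. The upper bound rests on a partial Legendre transformation.

## 1 Introduction

We consider the Cauchy problem
$$
\begin{cases}
\partial_t\rho+\nabla\cdot(\rho u)=0,\\
\partial_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\nabla(\rho^\gamma/\gamma)=-\dfrac{\mu}{1+t}\rho u,\\
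(\rho,u)(0,x)=(1+\epsilon\rho_0(x),\,\epsilon u_0(x)),\qquad x\in\mathbb R^2 .
\end{cases}\tag{1.1}
$$
Here $\gamma>1$, $\mu\ge0$, and $\rho_0,u_0\in C_c^\infty(B_R)$ with $R\ge1$. The background density has been scaled to $1$. We write $T_\epsilon$ for the lifespan of the smooth solution with positive density.

### 1.1 Review of the literature

#### 1.1.1 Euler system without damping

The results closest to ours for $\mu=0$ are listed below.

| Author | Result | Data |
|---|---|---|
| Rammaha [21] | $T_\epsilon\lesssim\epsilon^{-2}$ | sign conditions, $\gamma=2$ |
| Hörmander [11], Sideris [22] | $T_\epsilon\gtrsim\epsilon^{-2}$ | irrotational |
| Alinhac [1] | $\lim\epsilon^2T_\epsilon$ | rotationally invariant |
| Alinhac [2] | $\lim\epsilon^2T_\epsilon$ for quasilinear wave equations | non-degenerate radiation field |
| Low Mach number theory, see [9, 10] | $T_\epsilon\gtrsim\epsilon^{-1}\log\log\epsilon^{-1}$ | general |

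We know of no bound of order $\epsilon^{-2}$ for general data. For Chaplygin gases, Hou and Yin [13] reach the reciprocal of the size of the vorticity.

In three dimensions, Klainerman, Wang, Yang and Yu [16] recently proved that the lower bound of John [14] and Hörmander [11] is attained for all irrotational data. They use the geometric theory begun by Christodoulou [5]. The preprint [25] extends their blow-up result to flows with vorticity and entropy.

#### 1.1.2 Euler system with damping

Sugiyama [23] found the order of the lifespan in one dimension. In $\mathbb R^2$, Hou and Yin [12] proved global existence for $\mu>1$ and irrotational data, and left open whether irrotationality can be dropped.

For $0<\mu\le1$, Lai and Schiavone [17] proved, under sign conditions on the data, that $T_\epsilon\lesssim\epsilon^{-2/(1-\mu)}$ if $\mu<1$ and $\log T_\epsilon\lesssim\epsilon^{-1}$ if $\mu=1$. Cai, Lai and Su [4] proved lower bounds of the same order for irrotational data. We remove all these hypotheses and identify the constant.

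Let $(\theta^L,u^L)$ solve the linearized problem
$$\partial_t\theta^L+\operatorname{div}u^L=0,\qquad \partial_tu^L+\tfrac{\mu}{1+t}u^L+\nabla\theta^L=0,\qquad(\theta^L,u^L)(0)=(\rho_0,u_0).$$
For $\mu\le1$ define
$$\mathcal F(q,y)=\lim_{t\to\infty}(1+t)^{\frac{1+\mu}2}\theta^L\big(t,(t+q)(\cos y,\sin y)\big),\qquad \tau_*=\frac1{\sup(-\partial_q\mathcal F)} .$$
Lemma 2.4 shows that $\mathcal F$ exists, and that $0<\tau_*<\infty$ unless $\rho_0\equiv0$ and $\operatorname{div}u_0\equiv0$. In that exceptional case $\tau_*=\infty$.

**Theorem 1.1.** *Let $\rho_0,u_0\in C_c^\infty(\mathbb R^2)$ be arbitrary.*

*(i) If $0\le\mu<1$, then*
$$\lim_{\epsilon\to0}\epsilon^{\frac2{1-\mu}}T_\epsilon=\Big(\frac{(1-\mu)\tau_*}{\gamma+1}\Big)^{\frac2{1-\mu}}.$$

*(ii) If $\mu=1$, then $\displaystyle\lim_{\epsilon\to0}\epsilon\log T_\epsilon=\frac{2\tau_*}{\gamma+1}$.*

*(iii) If $\mu>1$, then $T_\epsilon=\infty$ for all small $\epsilon$.*

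**Remark 1.1.** The theorem determines the time of breakdown to leading order. It does not describe the singularity. In the exceptional case it says only that the limits in (i) and (ii) are infinite.

**Remark 1.2.** The main difficulty occurs for $\mu<1$. The vortex then evolves on the time scale $\epsilon^{-1/(1-\mu)}$, the square root of the lifespan. Afterwards there is no useful bound for $\|\nabla u\|_{L^\infty}$. We therefore differentiate only along particle paths. The resulting energy identity contains a term linear in $\nabla u$, which we remove by weighting each sound wave with a power of a Doppler factor.

**Remark 1.3.** Several ingredients come from earlier work.

- The weighted estimates are of Klainerman–Sideris type [15], as in [4], and the Burgers approximation is that of [11, 14].
- Regularity along particle paths for bounded vorticity goes back to Gamblin [8] in the incompressible case. Energies built on material derivatives appear in [18].
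- Lemma 6.2 is in the spirit of the Coulomb gauge [24].
- Unfolding a singularity by a change of variables is Alinhac's idea [2], and the favourable sign in (7.5) corresponds to Christodoulou's coercive spacetime term [5].

Section 2 contains preliminaries, and Section 3 reduces the theorem to three propositions. Section 4 treats the exterior region, Sections 5 and 6 the interior region, and Section 7 the upper bound. Commutator estimates are collected in the appendix.

## 2 Preliminaries

We write $\|\cdot\|$ for the $L^2$ norm, $\langle t\rangle=1+t$, $(r,y)$ for polar coordinates, $q=r-t$ and $\langle q\rangle=1+|q|$. Put
$$\beta=\frac\mu{\langle t\rangle},\quad \sigma=\min(\mu,\tfrac32),\quad b=\langle t\rangle^{-\frac{1+\sigma}2},\quad \kappa=\epsilon\langle t\rangle^{-\mu},\quad \tau(t)=\frac{\gamma+1}2\,\epsilon\int_0^tb\,dt'.$$
Parts (i) and (ii) of the theorem say that $\tau(T_\epsilon)\to\tau_*$.

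### 2.1 Reformulating as a hyperbolic system

Let $\theta=(\rho^{\gamma-1}-1)/(\gamma-1)$, $c^2=1+(\gamma-1)\theta$, $U=(\theta,u)$ and $D=\partial_t+u\cdot\nabla$. Then
$$D\theta+c^2\operatorname{div}u=0,\qquad Du+\beta u+\nabla\theta=0.\tag{2.1}$$
With $\omega=\operatorname{curl}u$, the quantity $\varpi=\langle t\rangle^\mu\omega/\rho$ satisfies $D\varpi=0$. Hence, while $|\theta|$ is small,
$$\|\omega\|_{L^1\cap L^\infty}\lesssim\kappa.\tag{2.2}$$

By the local theory [19], $U$ is smooth and supported in $q\le R$. On any fixed time interval, $U=\epsilon U^L+O(\epsilon^2)$ in every $C^k$, where $U^L=(\theta^L,u^L)$.

**Lemma 2.1.** *If $|\theta|$ is small and $u$, $\nabla\theta$, $\operatorname{div}u$ are bounded on $[0,T)\times\mathbb R^2$, with $T<\infty$, then $T_\epsilon>T$.*

*Proof.* By (2.2) and the logarithmic inequality of [3], $\|\nabla U\|_{L^\infty}\le C\log(e+\|U\|_{H^3})$. The $H^3$ energy inequality then bounds $\|U\|_{H^3}$. ∎

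### 2.2 Reformulating as a wave equation

Suppose the flow is irrotational in a region that contains the outward ray from each of its points. There $u=\nabla\phi$ with $\phi=-\int_r^\infty u_r\,dr$, and $\theta=-\phi_t-\beta\phi-\frac12|\nabla\phi|^2$. So
$$\phi_{tt}+2\nabla\phi\cdot\nabla\phi_t+\phi_i\phi_j\phi_{ij}-c^2\Delta\phi+(\beta\phi)_t+\beta|\nabla\phi|^2=0 .$$

For $\mu\le1$, write $\phi=\epsilon b\,\psi(s,q,y)$, and put $s=\log\langle t\rangle$, $\delta=\langle t\rangle^{-1}$ and $\lambda=d\tau/ds$. Insert
$$\partial_t=\delta\partial_s-\partial_q,\qquad r^{-1}=\frac{\delta}{1+\delta(q-1)},\qquad \epsilon b=\frac{2\lambda\delta}{\gamma+1},$$
and divide by $-2\epsilon b\delta$. The leading multiples of $\psi_q$ cancel by the choice of $b$, and we obtain
$$\psi_{sq}+\lambda\psi_q\psi_{qq}=\delta\Big(\tfrac12G^{AB}\psi_{AB}+G^a\psi_{aq}+G^0\Big),\qquad G^{AB}=\operatorname{diag}(1,-1)+\delta\tilde G^{AB}.\tag{2.3}$$
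Here $A,B\in\{s,y\}$ and $a\in\{s,q,y\}$. The coefficients $\tilde G^{AB},G^a,G^0$ are smooth functions of $(\delta,\lambda,q,\psi,\partial\psi)$. Also $U=\epsilon b\,[\psi_q(1,x/r)+O(\delta)]$. The linearized problem gives the same equation with $\lambda=0$.

### 2.3 Vector fields and useful inequalities

Let $Z$ range over $\partial_t,\partial_1,\partial_2$, $S=\langle t\rangle\partial_t+x\cdot\nabla$ and $\Omega=\partial_y$. On vectors, $\Omega$ acts on the polar components. Put $|f|_k=\sum_{|\alpha|\le k}|Z^\alpha f|$.

The pair $W=(\vartheta,v)=Z^\alpha U$ satisfies
$$\partial_t\vartheta+\operatorname{div}v=N_1,\qquad\partial_tv+\beta v+\nabla\vartheta=N_2+N_3.\tag{2.4}$$
Here $N_1,N_2$ are combinations of $Z^{\alpha'}U\,\nabla Z^{\alpha''}U$ with $|\alpha'|+|\alpha''|\le|\alpha|$. The term $N_3$ is a combination of $\langle t\rangle^{-j}Z^{\alpha'}u$ with $j\ge2$ and $|\alpha'|<|\alpha|$.

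Sobolev's inequality on circles and integration in $r$ give, for $j=0,1$ and with norms taken over $\{|x'|\ge r\}$,
$$r\langle q\rangle^j|f(x)|^2\lesssim\sum_{i\le1}\|\Omega^if\|\big(\|\Omega^if\|+\|\langle q\rangle^j\partial_r\Omega^if\|\big).\tag{2.5}$$

**Lemma 2.2.** *For any $W=(\vartheta,v)$ put $F=(\partial_t\vartheta+\operatorname{div}v,\ \partial_tv+\nabla\vartheta)$. In $q\le R$,*
$$\langle q\rangle\big(|\partial_tW|+|\nabla\vartheta|+|\operatorname{div}v|\big)\lesssim|W|_1+\langle t\rangle|F|+r|\operatorname{curl}v| .$$
*The last term is not needed for $\operatorname{div}v$. Where $r\ge\langle t\rangle/4$, the right side also bounds $\langle q\rangle|\nabla v|$.*

*Proof.* Modulo $O(|v|+|\Omega v|)$ we have $r\partial_rv_r=r\operatorname{div}v$ and $r\partial_rv_y=r\operatorname{curl}v$. Hence $S\vartheta$ and the two polar components of $Sv$ show that
$$r\partial_r\vartheta-\langle t\rangle\operatorname{div}v,\qquad r\operatorname{div}v-\langle t\rangle\partial_r\vartheta,\qquad r\operatorname{curl}v-\langle t\rangle r^{-1}\partial_y\vartheta$$
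are $O(|W|_1+\langle t\rangle|F|)$. Solve the first two relations for $\operatorname{div}v$ and $\partial_r\vartheta$, and use the third for $r^{-1}\partial_y\vartheta$. The remaining bounds follow. ∎

**Lemma 2.3.** *Let $\partial_t\varsigma+\operatorname{div}m=0$ and $\partial_tm+\beta m+\nabla\varsigma=G$, with data supported in $B_R$. Then*
$$\langle t\rangle^{\sigma/2}\|(\varsigma,m)(t)\|\lesssim\|(\varsigma,m)(0)\|+\int_0^t\langle t'\rangle^{\sigma/2}\|G\|\,dt' .$$

*Proof.* We may assume $\mu>0$. Put $g=\langle t\rangle^{-2}\varsigma(0,x/\langle t\rangle)$. Define $\Psi$ by $\Psi(0)=0$ and $\partial_t\Psi=-m+xg/\langle t\rangle$, so that $\varsigma=\operatorname{div}\Psi+g$. With $B=\frac\sigma2(1+\mu-\sigma)>\sigma^2/4$, the functional
$$I=\langle t\rangle^\sigma\int\Big(\varsigma^2+|m|^2-\sigma\frac{m\cdot\Psi}{\langle t\rangle}+B\frac{|\Psi|^2}{\langle t\rangle^2}\Big)dx$$
is positive definite. Differentiation gives
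$$I'\le\langle t\rangle^{\sigma-1}\int\Big(2(\sigma-\mu)|m|^2+(\sigma-2)B\frac{|\Psi|^2}{\langle t\rangle^2}\Big)dx+C\big(\langle t\rangle^{\frac\sigma2-2}\|\varsigma(0)\|+\langle t\rangle^{\frac\sigma2}\|G\|\big)I^{1/2}.$$
The integral is nonpositive and $\sigma<2$, so the lemma follows. ∎

**Lemma 2.4.** *Let $\mu\le1$, and let $b\psi^L$ be the potential of $u^L$ near the light cone. Then $\mathcal F$ exists, and $\psi^L_q=\mathcal F+O(\delta)$ in every $C^k$ on every strip $|q|\le q_0$. Moreover,*
$$|(\langle q\rangle\partial_q)^i\partial_y^j\mathcal F|\lesssim\langle q\rangle^{-1/2},$$
*and $\tau_*<\infty$ unless $\rho_0\equiv\operatorname{div}u_0\equiv0$.*

*Proof.* Lemma 2.3 and induction give $\||U^L|_k\|\lesssim\langle t\rangle^{-\mu/2}$ for all $k$. Lemma 2.2 and (2.5) then give $|U^L|_k\lesssim b\langle q\rangle^{-1/2}$ for $r\ge\langle t\rangle/4$ and $t\ge8R$.

Since $\partial_s=S+(1-q)\partial_r$, the function $\psi^L$ is bounded in every $C^k$ on strips. By (2.3), $\psi^L_{sq}=O(\delta)$. This gives the convergence and the bounds. Since $\mathcal F$ vanishes for $q\ge R$ and tends to $0$ as $q\to-\infty$, we have $\tau_*<\infty$ unless $\mathcal F\equiv0$.

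Suppose $\mathcal F\equiv0$, and put $\Theta=\langle t\rangle^{\mu/2}\theta^L$. Lemma 2.2 gives $\|\langle q\rangle\partial\Theta\|\lesssim1$, so $\|\partial\Theta(t)\|\to0$. On the other hand,
$$\Box\Theta+\tfrac{\mu(2-\mu)}4\langle t\rangle^{-2}\Theta=0,$$
so the energy of the Fourier mode $\xi$ changes by at most a factor $e^{C/|\xi|}$. Hence $\Theta\equiv0$, that is, $\rho_0\equiv\operatorname{div}u_0\equiv0$. The converse is clear. ∎

Let $\mathcal W(\tau,q,y)$ solve $\mathcal W_\tau+\mathcal W\mathcal W_q=0$ with $\mathcal W|_{\tau=0}=\mathcal F$. Thus $\mathcal W=\mathcal F(q-\tau\mathcal W,y)$. For $\tau\le\tau_1<\tau_*$, all its derivatives with respect to $\partial_\tau$, $\langle q\rangle\partial_q$ and $\partial_y$ are bounded.

## 3 Reduction to bootstrap arguments

Fix $0<\tau_1<\tau_*$, or any $\tau_1>0$ if $\mu>1$. Let $T=\sup\{t:\tau(t)\le\tau_1\}$. If $\mu>1$, then $T=\infty$ for small $\epsilon$.

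If $\mu<1$, put $h=\epsilon^{1/(1-\mu)}$, so that $T\approx h^{-2}$. If $\mu\ge1$, put $1/h=\infty$. Define the *exterior region*
$$\mathcal O=\{t\le4/h\}\cup\{q\ge t^{1/4}-2/h\},\qquad 0\le t<\min(T,T_\epsilon),$$
and write $\mathcal O_t$ for its time slices. From now on $\epsilon$ is small.

**Proposition 3.1.** *In $\mathcal O$, the vorticity is supported in a fixed ball, and*
$$\||U|_{40}\|_{L^2(\mathcal O_t)}\lesssim\epsilon\langle t\rangle^{-\sigma/2},\qquad|U|_{21}\lesssim\epsilon b+\kappa\mathbf 1_{\{r\le\langle t\rangle/2\}}.\tag{3.1}$$
*Let $\mu\le1$, $\tau_0>0$ and $q_0>0$. Then, as $\epsilon\to0$, $\psi_q-\mathcal W\to0$ in $C^{35}_{s,q,y}$ on $\{\tau_0\le\tau\le\tau_1,\ |q|\le q_0,\ t<T_\epsilon\}$.*

**Proposition 3.2.** *Let $\mu<1$. For $4/h\le t<\min(T,T_\epsilon)$ and $q\le-1/h$,*
$$|U|\lesssim h,\qquad|\nabla\theta|+|\operatorname{div}u|\lesssim h^2\sqrt{\log(1/h)}.$$

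**Proposition 3.3.** *If $\mu\le1$, then $\limsup_{\epsilon\to0}\tau(T_\epsilon)\le\tau_*$.*

*Proof of Theorem 1.1.* The regions in Propositions 3.1 and 3.2 cover all of space. By Lemma 2.1, $T_\epsilon\ge T$. This proves (iii). For $\mu\le1$ it gives $\liminf\tau(T_\epsilon)\ge\tau_*$, since $\tau_1<\tau_*$ is arbitrary. Proposition 3.3 completes the proof. ∎

## 4 The estimate in the exterior region

We prove Proposition 3.1. All norms in this section are taken over $\mathcal O_t$. We make the bootstrap assumptions
$$E:=\langle t\rangle^{\sigma/2}\big\||U|_{40}+|\nabla U|_{40}\big\|\le K\epsilon,\qquad X_{21}\le K,\qquad\text{where } X_k:=\epsilon^{-1}\||\varpi|_k\|_{L^1\cap L^4}.$$
Constants $C_K$ may depend on $K$. Constants $C_*$ and implicit constants do not.

Put $\eta(t)=\sup_{\mathcal O_t}|U|_{21}$. By Sobolev's inequality, $\eta\le C_K\epsilon$. Hence $\omega=0$ in $\mathcal O\cap\{r\ge\langle t\rangle/4,\ t\ge8R\}$. For $t>4/h$ we use here that the boundary of $\mathcal O$ moves faster than the fluid.

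**Step 1: the region $r\ge\langle t\rangle/4$, $t\ge8R$.** By (2.5) with $j=0$, $|U|_{39}\le C_K\epsilon b\le C_K/\langle t\rangle$. Lemma 2.2 and (2.4) then give $\langle q\rangle|\nabla Z^\alpha U|\le C_K|U|_{|\alpha|+1}$ for $|\alpha|\le39$. By (2.5) with $j=1$,
$$|U|_{38}\le C_K\epsilon b\langle q\rangle^{-1/2}.\tag{4.1}$$

**Step 2: the region $r\le\langle t\rangle/2$.** This region meets $\mathcal O$ only for $t\le4/h$. Let $t\ge8R$. Let $\chi$ be a cutoff at scale $\langle t\rangle$, equal to $1$ for $r\le\langle t\rangle/2$ and to $0$ for $r\ge3\langle t\rangle/4$. Let $\eta_-$ be the supremum of $|U|_{21}$ on its support.

For $W=Z^\alpha U$ with $|\alpha|\le k\le21$, Lemma 2.2 gives
$$|\nabla(\chi\vartheta)|+|\operatorname{div}(\chi v)|+|\operatorname{curl}(\chi v)|\lesssim(\langle t\rangle^{-1}+\eta_-)|U|_{22}+|\omega|_k .$$
Convolution with $|x|^{-1}$ maps $L^1\cap L^4$ to $L^\infty$. On the disc $r\le\langle t\rangle$, it maps $L^2\cap L^4$ to $L^\infty$ with norm $O(\log(2+t))$. Thus
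$$\sup\chi|U|_k\lesssim C_K\epsilon\langle t\rangle^{-\sigma/2}\log(2+t)\,(\langle t\rangle^{-1}+\eta_-)+\kappa X_k .$$
The coefficient of $\eta_-$ is at most $\epsilon^{1/2}$. Take $k=21$, use (4.1) where $\chi\ne1$, and absorb $\eta_-$. Inserting the result back gives
$$\sup_{r\le\langle t\rangle/2}|U|_k\lesssim\iota+\kappa X_k,\qquad\iota:=C_K\big(\epsilon b\langle t\rangle^{-1/4}+\epsilon^{1/2}\kappa\big).\tag{4.2}$$
On $[0,\min(T,4/h)]$ we have $\int\iota\,dt=o(1)$ and $\int\kappa\,dt\le C_*$.

The same argument bounds the gradient of $\chi u-\nabla^\perp\Delta^{-1}\omega$ by $\iota$, because the estimate for $\operatorname{div}v$ in Lemma 2.2 has no curl term. Put $Y=\epsilon^{-1}\|\nabla\varpi\|_{L^1\cap L^4}$. The logarithmic inequality and (2.2) give
$$|\nabla u|\lesssim\iota+\kappa\log(e+Y)\quad\text{on }\operatorname{supp}\omega.$$
For $t\le8R$, this bound and (4.2) hold everywhere by the local theory.

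Since $D\varpi=0$, we get $Y'\lesssim(\iota+\kappa\log(e+Y))Y$. Hence $Y\le C_*$. Commuting $D\varpi=0$ with $Z^\alpha$ gives
$$X_1'\lesssim(\iota+\kappa)(1+X_1),\qquad X_k'\lesssim\sum_{j=1}^k(\iota+\kappa X_j)X_{k+1-j}\quad(k\ge2).$$
The last inequality is linear in $X_k$. By induction, $X_{21}\le C_*$.

**Step 3: the strip near the light cone.** If $\mu>1$, (4.1) already contributes only $o(1)$ to $\int\eta\,dt$. So let $\mu\le1$. Choose $q_0=q_0(K)\ge R$ so large that (4.1) gives $|U|_{38}\le\epsilon b$ for $|q|\ge q_0$.

By (4.1), $|\psi_q|\le C_K$. So the characteristics of $\partial_s+\lambda\psi_q\partial_q$ move by at most $C_K\tau_1$ in $q$. On the strip $|q|\le q_0+C_K\tau_1$, $t\ge t_0$, with $t_0$ large, $\psi$ is bounded in $C^{38}$ by a constant $C(K,q_0)$. By (2.3), $d=\psi_q-\mathcal W$ satisfies
$$d_s+\lambda\psi_qd_q+\lambda\mathcal W_qd=O(\delta)\quad\text{in }C^{36}.$$
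At $t=t_0$ we have $d=O(1/t_0)+O_{t_0}(\epsilon)$, by Lemma 2.4 and the local theory. Since $\int\lambda\,ds\le\tau_1$, integration along characteristics gives
$$\|d\|_{C^{35}(|q|\le q_0,\ t\ge t_0)}\le C(K,q_0)/t_0+C(K,q_0,t_0)\,\epsilon.\tag{4.3}$$

Take $t_0$ large and then $\epsilon$ small. The bounds on $\mathcal W$ give $|U|_{21}\le C_*\epsilon b$ in the strip. The interval $[0,t_0]$ contributes $o(1)$ to $\int\eta\,dt$. Together with Step 2, this proves, for every $\mu$,
$$\int\eta\,dt\le C_*.\tag{4.4}$$

**Step 4: the energy.** The pair $Z^\alpha(\rho-1,\rho u)$, $|\alpha|\le40$, solves the system of Lemma 2.3 with $\langle t\rangle^{\sigma/2}\|G\|\lesssim(\eta+\langle t\rangle^{-2})E$. The region $\mathcal O$ contains the backward light cones of its points, so we may extend $G$ by zero. Therefore
$$\langle t\rangle^{\sigma/2}\||U|_{40}\|\lesssim\epsilon+\int_0^t(\eta+\langle t'\rangle^{-2})E\,dt'.\tag{4.5}$$

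For $W=Z^\alpha U$ put $e=\frac12(c^{-2}|\nabla\vartheta|^2+|\nabla v|^2)$. Then (2.4) gives
$$\partial_te+\operatorname{div}(eu+\partial_j\vartheta\,\partial_jv)=-\beta|\nabla v|^2+\mathrm{Err}_1,$$
$$\partial_t(v\cdot\nabla\vartheta)-\operatorname{div}(v\,\partial_t\vartheta+v\operatorname{div}v-v\cdot\nabla v)=\partial_iv_j\partial_jv_i-|\nabla\vartheta|^2+\mathrm{Err}_2 .$$
Here $\mathrm{Err}_1$ and $\langle t\rangle^{-1}\mathrm{Err}_2$ have $L^1$ norm $\lesssim(\eta+\langle t\rangle^{-2})\langle t\rangle^{-\sigma}E^2$.

Add $\sigma/(2\langle t\rangle)$ times the second identity to the first. Up to such errors, the right side is at most $-\sigma e/\langle t\rangle$. Multiply by $\langle t\rangle^\sigma$, sum over $|\alpha|\le40$ and integrate, restarting at $t=4/h$.

For $t>4/h$ the boundary moves with speed $1+\frac14t^{-3/4}$, while $|U|\le C_K/t$ there. So the flux of $e$ has a good sign and controls $t^{-3/4}e$. It absorbs the boundary terms of the second identity, up to $Ct^{-5/4}\int_{\partial\mathcal O_t}|U|_{40}^2$. By the trace inequality, this remainder is $\lesssim t^{-5/4-\sigma}E^2$.

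Using (4.4) and (4.5), we obtain
$$E(t)^2\le C_*\epsilon^2+C_*\int_0^t(\eta+\langle t'\rangle^{-5/4})E^2\,dt'.$$
By Gronwall's inequality, $E\le C_*\epsilon$. Choosing $K$ large closes the bootstrap.

Now (3.1) follows from (4.1) and (4.2), and the support statement from (4.4). The convergence follows from (4.3), since $q_0$ and $t_0$ may be taken arbitrarily large. ∎

## 5 The estimate of the lower order material derivatives

In this section and the next, $\mu<1$ and $3/h\le t<\min(T,T_\epsilon)$. Note that $t\lesssim h^{-2}$.

### 5.1 Removing the outgoing wave

**Lemma 5.1.** *In $\mathcal O$ we have $\langle q\rangle^j|\partial_t^jZ^\alpha U|\lesssim|U|_{j+|\alpha|}$ for $j+|\alpha|\le21$. Where $r\ge\langle t\rangle/4$, the same holds with $\partial_t^j$ replaced by any spacetime derivative $\partial^j$.*

*Proof.* By (3.1), $\langle t\rangle|U|_{21}\lesssim1$. Use induction on $j$. Apply Lemma 2.2 to $W=\partial_t^{j-1}Z^\alpha U$ and multiply by $\langle q\rangle^{j-1}$.

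The induction hypothesis bounds the term $|W|_1$ and the damping terms, since $\langle q\rangle\lesssim\langle t\rangle$. It bounds the curl term too, since $r\lesssim1$ on the support of $\omega$. The quadratic terms contribute $\langle t\rangle|U|_{j+|\alpha|}^2\lesssim|U|_{j+|\alpha|}$. The argument for $\partial^j$ is the same. ∎

Let $\chi=\chi_0(hq)$, where $\chi_0=1$ on $(-\infty,-1]$ and $\chi_0=0$ on $[-\frac12,\infty)$. In $q\ge-1/h$, replace $U$ by
$$\tilde u=\nabla(\chi\phi),\qquad\tilde\theta=-(\partial_t+\beta)(\chi\phi)-\tfrac12|\tilde u|^2 .$$
Until the end of Section 6, $U$, $c$ and $D$ refer to this modified flow. It has the same vorticity, and
$$\operatorname{div}u=-c^{-2}D\theta+f,\qquad a:=Du+\beta u=-\nabla\theta.\tag{5.1}$$
Here $f$ is supported in $\Sigma=\{-1\le hq\le-\frac12\}\subset\mathcal O$.

Integrating $u_r$ along rays and using (3.1) gives $|\phi|\lesssim1$ and $\|\phi\|_{L^2(\Sigma_t)}\lesssim h^{-\mu/2}$. Lemma 5.1 then gives, for $j\le10$,
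$$|\partial^jU|\lesssim h^{j+1}\ \text{ on }\Sigma,\qquad\|\partial^jU\|_{L^2(\Sigma_t)}\lesssim h^{j+1-\mu/2}.\tag{5.2}$$

Write $U^{(k)}=D^kU$, and similarly for other functions. Lemma 5.1 also gives
$$|U^{(k)}|\lesssim h^{k+1},\qquad\|U^{(k)}\|\lesssim h^{k+1/2}\qquad(k\le8,\ \ 3/h\le t\le4/h).\tag{5.3}$$
The physical energy of the original flow does not increase. So, as long as $|\theta|$ is small,
$$\|U\|\lesssim h^{1-\mu/2},\qquad\|\omega\|_{L^1\cap L^\infty}\lesssim h.\tag{5.4}$$

### 5.2 Bootstrap assumptions

Put
$$\ell=\sqrt{\log(1/h)},\qquad\nu(t)=h^{3/4}\exp(\ell^{3/2}h^2t),\qquad M_k=h^2\nu^{k-2}.$$
Then $h^{3/4}\le\nu\le h^{3/4-o(1)}$, $M_iM_j=h^2M_{i+j-2}$, and $h^{1-\mu/2}\le M_0\le h^{1/2}$. We assume
$$\|U^{(8)}\|\le M_8,\qquad\|U^{(k)}\|_{L^\infty}\le M_k\quad(0\le k\le6).\tag{5.5}$$
By (5.3), these bounds hold with a factor $o(1)$ on $[3/h,4/h]$. We show that they hold with a factor $o(1)$ for as long as they hold at all.

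We use two abbreviations.

- $g=O_X(m)$ means $\|g\|_{L^p}\lesssim_pm$ for every $p\in[2,\infty)$.
- $g=O_Y(m)$ means $g=g_1+g_2$ with $\|g_1\|_{L^\infty}\lesssim m$ and $g_2=O_X(m)$.

Thus $O_X(m)O_Y(m')=O_X(mm')$, and Riesz transforms preserve $O_X$. Splitting at the frequencies $\nu$ and $1$ gives
$$g=O_Y(\nu\|g\|+\ell\|\nabla g\|),\qquad\|g\|_{L^\infty}\lesssim\nu\|g\|+\ell\|\nabla g\|+\|\nabla g\|_{L^4}.\tag{5.6}$$

Let $A=\nabla u$, with $A_{ij}=\partial_ju_i$. Let $\mathcal R=\nabla^2\Delta^{-1}$, and let $\mathbb P$ be the Leray projection.

### 5.3 Equations of derivatives

The Lie derivative along $D$ commutes with $d$, and $D^jx=u^{(j-1)}$. Apply its powers to the forms $a\cdot dx=-d\theta$, $u\cdot dx$ and $dx_1\wedge dx_2$. This gives
$$\nabla\theta^{(k)}=-a^{(k)}-\sum_{j=1}^k\tbinom kj(\nabla u^{(j-1)})^Ta^{(k-j)},\tag{5.7}$$
$$u^{(k)}=\beta_ku-\sum_{j=1}^k\tbinom kj(\nabla u^{(j-1)})^Tu^{(k-j)}+\nabla g_k,\tag{5.8}$$
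$$\operatorname{div}u^{(k)}=J_{k+1}-\sum_{j=1}^k\tbinom{k+1}j\,\nabla u_1^{(j-1)}\wedge\nabla u_2^{(k-j)}.\tag{5.9}$$
Here $g_k$ has compact support and $\beta_k=\langle t\rangle^\mu\partial_t^k\langle t\rangle^{-\mu}=O(h^k)$. Also $J_1=\operatorname{div}u$ and $J_{k+1}=DJ_k+J_1J_k$. By (5.1) and (5.2),
$$J_k=-c^{-2}\theta^{(k)}+P_k+O_X(h^{k+1/2}),\qquad k\le9.$$
The term $P_k$ is a sum of products $G(\theta)\theta^{(i_1)}\cdots\theta^{(i_n)}$ with $G$ smooth, $n\ge2$, $i_l\ge1$ and $\sum i_l=k$.

Taking the curl of (5.8), we see that $\operatorname{curl}u^{(k)}-\beta_k\omega$ and $\operatorname{div}u^{(k)}-J_{k+1}$ are both combinations of the products
$$\nabla u^{(i)}\,\nabla u^{(j)},\qquad i\le j,\quad i+j=k-1.\tag{5.10}$$

**Lemma 5.2.** *Assume (5.5) up to a time $t\ge4/h$. Put $x_0=h$ and $x_k=M_{k+1}$ for $k\ge1$. Then the following hold at time $t$.*

*(a) $U^{(k)}=O_X(M_k)$ for $k\le7$; $\nabla U^{(k)}=O_X(x_k)$ for $k\le6$; and $\|\nabla U^{(7)}\|\lesssim M_8$.*

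*(b) $|U|\lesssim h$; $|U^{(k)}|\lesssim\ell M_{k+1}$ for $1\le k\le6$; $U^{(7)}=O_Y(\ell M_8)$; and $|\nabla\theta|+|\operatorname{div}u|\lesssim\ell h^2$.*

*(c) $\nabla u^{(k)}=O_Y(\ell M_{k+2}+h^{k+1})$ for $k\le6$, and $\nabla u^{(7)}=-\mathcal R(c^{-2}\theta^{(8)})+O_X(\ell hM_8)$.*

*(d) $\mathbb Pu^{(8)}=O_X(\ell hM_8)$.*

*Proof.* (a) We have $|\operatorname{div}u|\lesssim M_1\le\nu$. So the flow map has Jacobian comparable to $1$ on $[t-1/\nu,t]$. In Lagrangian coordinates $D$ is a time derivative. Interpolation in time between (5.4) and (5.5) gives $\|U^{(k)}\|\lesssim M_k$ for $k\le8$. Hence $U^{(k)}=O_X(M_k)$ for $k\le6$.

For $k\le5$, both $J_{k+1}$ and $a^{(k)}$ are $O_X(M_{k+1})$. Moreover $x_ix_j\le x_{i+j+1}$ and $x_j\le h\nu^j$. Induction on $k$, using (5.10), the Calderón–Zygmund inequality and (5.7), gives $\nabla U^{(k)}=O_X(x_k)$ for $k\le5$.

Put $m=\|\nabla U^{(7)}\|$. By Sobolev's inequality, $U^{(7)}=O_X(M_7+m)$. The case $k=6$ of the same argument gives $\nabla U^{(6)}=O_X(M_7+m)$. The case $k=7$, in $L^2$, gives $m\lesssim M_8+\nu(M_7+m)$. Hence $m\lesssim M_8$.

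(b) Apply (5.6) to $U^{(k)}$ for $k\ge1$. Apply it also to $\theta$ and $u-\mathbb Pu$, whose gradients are $O_X(M_1)$; here $\ell M_1\le h$. The Biot–Savart law gives $|\mathbb Pu|\lesssim h$. The last bound follows from (5.1).

As consequences of (a) and (b), we have
$$P_k=O_X(\ell h^2M_{k-1})\quad(k\le8),\qquad\|P_9\|\lesssim\ell h^2M_8.$$

(c) We use induction on $k$. For $k\le6$, (5.6) gives $\mathcal R(c^{-2}\theta^{(k+1)})=O_Y(\ell M_{k+2})$. The other terms of $J_{k+1}$, and $\beta_k\omega$, are $O_X(\ell hM_{k+1}+h^{k+1})$ for $k\le7$.

By the induction hypothesis, each product (5.10) is $O_X(\ell x_iM_{j+2}+x_ih^{j+1})$. Here $x_iM_{j+2}\le hM_{k+1}$. For the second term there are two cases.

- If $i\le1$, then $x_ih^{j+1}=h^{k+1}$.
- If $i\ge2$, then $j\ge2$, so $h^{j+1}\le\nu^{j+2}$ and $x_ih^{j+1}\le M_{k+2}$.

This proves the first claim. For $k=7$ we have $j\ge3$, so $h^j\le\nu^{j+1}$. This gives $x_ih^{j+1}\le hM_8$ when $i\ge2$. Since also $h^8\le hM_8$, the second claim follows.

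(d) Use (5.8) with $k=8$. The term $j=8$ equals a multiple of $A^Tu^{(7)}$ modulo a gradient. Every term is then $O_X(\ell hM_8)$ by (a) and (b). ∎

Part (b) improves the second assumption in (5.5), and it contains the bounds of Proposition 3.2. It remains to improve the first assumption.

## 6 The estimate of $U^{(8)}$

We use the notation of the appendix: $\Lambda=|\nabla|$, $\mathbf R=\nabla\Lambda^{-1}$, the norm $\|\cdot\|_*$, and the relation $\simeq$. Brackets $\langle\cdot,\cdot\rangle$ denote the $L^2$ inner product.

By Lemma 5.2 and (5.4),
$$\|A\|_*+\|u\|_{C^{1/2}}+\|c-1\|_{C^{1/2}}\lesssim h,\qquad|\nabla c|+|Dc|+|Du|+|\operatorname{div}u|\lesssim\ell h^2 .$$
Put $\mathfrak r=\ell h^2+h^{1/4}\langle t\rangle^{-1}$. We call a function *negligible* if its $L^2$ norm is $O(\mathfrak rM_8)$.

### 6.1 The top order system

Define
$$\vartheta=\theta^{(8)}/c,\qquad v=u^{(8)}-\tfrac12Au^{(7)},\qquad\zeta=\mathbf R\cdot v,\qquad z=\vartheta-i\zeta .$$
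By Lemma 5.2, $Au^{(7)}$ and $\mathbb Pv$ are $O_X(\ell hM_8)$. Since $v=-\mathbf R\zeta+\mathbb Pv$, we have
$$\|z\|\lesssim\|U^{(8)}\|+\ell hM_8,\qquad\|U^{(8)}\|\lesssim\|z\|+\ell hM_8.\tag{6.1}$$

**Lemma 6.1.** *Modulo negligible terms,*
$$D\vartheta+c\Lambda\zeta=-B_1\vartheta,\qquad D\zeta-c\Lambda\vartheta=-B_2\zeta-\beta\zeta,$$
*where*
$$B_1=\tfrac{17}2A_{ij}\mathcal R_{ij},\qquad B_2=-\mathbf R\cdot(8A^T+\tfrac12A)\mathbf R+[D,\mathbf R_j]\mathbf R_j .$$

*Proof.* Take $k=8$ in (5.7). Lemma 5.2 gives
$$a^{(k)}=O_Y(\ell M_{k+2})\ \ (k\le6),\qquad|a|\lesssim\ell h^2,\qquad a^{(7)}-u^{(8)}=O_Y(\ell hM_8).$$
So the terms with $j\ge2$ are negligible. The terms of $a^{(8)}$ in which $\beta$ is differentiated have norm $\lesssim\langle t\rangle^{-1}(h/\nu)M_8$, and are also negligible. Thus, modulo negligible terms,
$$Du^{(8)}+\beta u^{(8)}+\nabla\theta^{(8)}=-8A^Tu^{(8)}.$$

Next take $k=8$ in (5.9). In a product (5.10) with $i\ge1$ we have $j\ge4$, so $h^{j+1}\le M_{j+2}$. By Lemma 5.2(c), the product has norm $\lesssim\ell M_{i+1}M_{j+2}=\ell h^2M_8$. The two products with $i=0$ add up to $9\big(\operatorname{div}u\operatorname{div}u^{(7)}-\operatorname{tr}(A\nabla u^{(7)})\big)$. Hence, modulo negligible terms,
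$$c^{-2}D\theta^{(8)}+\operatorname{div}u^{(8)}=9\operatorname{tr}(A\nabla u^{(7)}).$$

Both $DA=\nabla u^{(1)}-A^2$ and $\nabla\operatorname{div}u$ are $O_X(h^2)$. So their products with $u^{(7)}$ are negligible. Passing to $(\vartheta,v)$, we get
$$Dv+\beta v+c\nabla\vartheta=-(8A^T+\tfrac12A)v,\qquad D\vartheta+c\operatorname{div}v=\tfrac{17}2c\operatorname{tr}(A\nabla u^{(7)}).$$

In the second equation, $\operatorname{div}v=\Lambda\zeta$. Insert Lemma 5.2(c). The operator $cA_{ij}[\mathcal R_{ij},c^{-1}-1]$ has norm $O(h^2)$ by Lemma A.2(i). This gives the equation for $\vartheta$.

Finally, apply $\mathbf R\cdot$ to the first equation. By (A.1), $\mathbf R\cdot(c\nabla\vartheta)+c\Lambda\vartheta$ is negligible. So are $A\mathbb Pv$ and, by (A.2), $[D,\mathbf R]\cdot\mathbb Pv$. This gives the equation for $\zeta$. ∎

Put $\mathsf s=\hat\xi\cdot A\hat\xi$. By (A.2) and $|\hat\xi|=1$, the operator $[D,\mathbf R_j]\mathbf R_j$ has symbol zero. Hence
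$$B_1\simeq_h\tfrac{17}2\mathsf s,\qquad B_2\simeq_h\tfrac{17}2\mathsf s.\tag{6.2}$$
The coefficients $8$ and $9$ in the proof differ; the term $-\frac12Au^{(7)}$ in $v$ was chosen to make these two symbols equal.

### 6.2 The first order correction

The operator $[D,\mathbf R_j]\mathbf R_j=-u\cdot\nabla-\mathbf R_j(u\cdot\nabla)\mathbf R_j$ is antisymmetric up to $O(\ell h^2)$. So is $ic\Lambda$, by (A.1). With $V=\mathbf R\zeta$, Lemma 6.1 therefore gives
$$\frac d{dt}\frac12\|z\|^2=-\frac{17}2\int\big(V\cdot AV+A_{ij}\vartheta\,\mathcal R_{ij}\vartheta\big)dx-\beta\|\zeta\|^2+O(\mathfrak rM_8^2).\tag{6.3}$$

Let $w=u/c$ and
$$\Pi=-\tfrac{17}2\big(w_j\mathbf R_j+\mathcal R_{ij}w_j\mathbf R_i\big).$$
Its symbol is $-i\mathsf p_1$, where $\mathsf p_1=17\,w\cdot\hat\xi$.

The principal part of $\frac d{dt}\langle\vartheta,\Pi\zeta\rangle$ is $-\langle c\Lambda\zeta,\Pi\zeta\rangle+\langle\vartheta,\Pi c\Lambda\vartheta\rangle$. By (A.1), we may move $c$ next to $w$ with an error $O(\ell h^3M_8^2)$. Since $\Lambda\zeta=-\operatorname{div}V$ and $\mathcal R_{ij}\Lambda\zeta=-\partial_jV_i$, what remains is
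$$-\frac{17}2\int\big((u\cdot V)\operatorname{div}V+V\cdot(u\cdot\nabla)V+\vartheta\,u\cdot\nabla\vartheta+u_j\partial_i\vartheta\,\mathcal R_{ij}\vartheta\big)dx.$$
Integrate by parts, using $\operatorname{curl}V=0$ and $\partial_i\mathcal R_{ij}\vartheta=\partial_j\vartheta$. The result is
$$\frac{17}2\int\big(V\cdot AV+A_{ij}\vartheta\,\mathcal R_{ij}\vartheta\big)dx,$$
which cancels the integral in (6.3) exactly. Hence
$$\frac d{dt}\Big(\frac12\|z\|^2+\langle\vartheta,\Pi\zeta\rangle\Big)\le\langle\vartheta,T_1\zeta\rangle+C\mathfrak rM_8^2,\qquad T_1=[D,\Pi]-B_1^*\Pi-\Pi B_2.$$

By Lemma A.2 and (6.2),
$$iT_1\simeq_{\ell h^2}(\mathcal X_0-17\mathsf s)\mathsf p_1,\qquad\mathcal X_0=D-(A^T\xi)\cdot\nabla_\xi .$$
This symbol is real, so $\|T_1+T_1^*\|\lesssim\ell h^2$. Since $\operatorname{Re}\langle iT_1z,z\rangle=\langle\vartheta,(T_1-T_1^*)\zeta\rangle$, we obtain
$$\frac d{dt}\Big(\frac12\|z\|^2+\langle\vartheta,\Pi\zeta\rangle\Big)\le\frac12\operatorname{Re}\langle iT_1z,z\rangle+C\mathfrak rM_8^2.\tag{6.4}$$

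The operator $T_1$ is quadratic in the flow, but it still contains $A$, for which we have no useful $L^\infty$ bound. The next correction removes all such terms at once.

### 6.3 The higher order correction

**Lemma 6.2.** *There are a function $\mathsf a=1+\mathsf a'$ and a vector field $\mathsf w=w+\mathsf w'$ such that*
$$\|(\mathsf a',\mathsf w')\|_{W^{1,8}}+\|D(\mathsf a',\mathsf w')\|_{L^\infty}+\|c\nabla\mathsf w-\mathsf aA\|_{L^\infty}+\|c\nabla\mathsf a-A\mathsf w\|_{L^\infty}\lesssim h^2 .$$

*Proof.* Let $\mathcal TF=-(1-\Delta)^{-1}\operatorname{div}F$, which maps $L^8$ to $W^{1,8}$. We have $\|w\|_{L^\infty}+\|\nabla w\|_{L^8}\lesssim h$. So the linear system
$$\mathsf a'=\mathcal T(\mathsf w_j\nabla w_j),\qquad\mathsf w_j'=\mathcal T(\mathsf a'\nabla w_j)$$
is solved by contraction in $W^{1,8}$, with a solution of norm $O(h^2)$.

For any $F$,
$$F-\nabla\mathcal TF=(1-\Delta)^{-1}(F-\nabla^\perp\operatorname{curl}F),$$
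and this is bounded by $\|F\|_{L^8}+\|\operatorname{curl}F\|_{L^4}$. For our choices of $F$, the curl is $\nabla\mathsf w_j\wedge\nabla w_j$ or $\nabla\mathsf a'\wedge\nabla w_j$. Both are $O(h^2)$ in $L^4$. Since $c\nabla w=A+O(\ell h^3)$ and $|A-A^T|\lesssim|\omega|\lesssim h$, the last two bounds follow.

For the material derivatives, let $g=\mathcal TF$ and $G=F-\nabla g$. Applying $D$ to $g+\operatorname{div}G=0$ gives
$$(1-\Delta)Dg=-\operatorname{div}\big(DF+A^T\nabla g-AG+G\operatorname{div}u\big)-g\operatorname{div}u .$$
Hence $\|Dg\|_{W^{1,4}}\lesssim\|DF\|_{L^4}+h\|F\|_{L^8}$. Lemma 5.2 gives $|Dw|\lesssim\ell h^2$ and $\|\nabla Dw\|_{L^4}\lesssim h^2$. Therefore
$$\|D(\mathsf a',\mathsf w')\|_{W^{1,4}}\lesssim h\|D(\mathsf a',\mathsf w')\|_{L^\infty}+\ell h^3,$$
and the first term on the right is absorbed. ∎

Put
$$\mathsf p=(\mathsf a+\mathsf w\cdot\hat\xi)^{17},\qquad\mathsf p_2=\mathsf p-1-\mathsf p_1 .$$
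Then $\mathsf p_2$ is a polynomial in $\hat\xi$. Each coefficient $g$ is a polynomial in $(\mathsf a',\mathsf w',w)$ with no constant term and no term linear in $w$ alone. By Lemma 6.2,
$$\|g\|_{C^{1/2}}+\|\nabla g\|_*+\|Dg\|_{L^\infty}\lesssim h^2.$$
Let $Q$ be the operator obtained from $\mathsf p_2$ by replacing $\hat\xi$ with $-i\mathbf R$, with the coefficients on the left. Then $\|Q\|\lesssim h^2$.

By (6.2) and Lemma A.2(i), $\|B_1-B_2\|\lesssim h$. So Lemma 6.1 gives $\|(D+ic\Lambda+B_1)z\|\lesssim hM_8$, and therefore
$$\frac d{dt}\operatorname{Re}\langle Qz,z\rangle=\operatorname{Re}\langle T_2z,z\rangle+O(\mathfrak rM_8^2),\qquad T_2=[D+ic\Lambda,Q]-B_1^*Q-QB_1.\tag{6.5}$$
By Lemma A.2,
$$T_2\simeq_{h^2}(\mathcal X-17\mathsf s)\mathsf p_2,\qquad\mathcal X=\mathcal X_0+c\,\hat\xi\cdot\nabla_x .$$

We have $c\,\hat\xi\cdot\nabla_x\mathsf p_1-17\mathsf s=O(\ell h^3)$. So, up to $O(\ell h^3)$, the symbol of $iT_1+T_2$ is
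$$(\mathcal X-17\mathsf s)\mathsf p=17(\mathsf a+\mathsf w\cdot\hat\xi)^{16}\,(\mathcal X-\mathsf s)(\mathsf a+\mathsf w\cdot\hat\xi).$$
Using $\mathcal X\hat\xi=-A^T\hat\xi+\mathsf s\hat\xi$, we compute
$$(\mathcal X-\mathsf s)(\mathsf a+\mathsf w\cdot\hat\xi)=D\mathsf a+D\mathsf w\cdot\hat\xi+\hat\xi\cdot(c\nabla\mathsf a-A\mathsf w)+\hat\xi\cdot(c\nabla\mathsf w-\mathsf aA)\hat\xi .$$
By Lemma 6.2, this is $O(\ell h^2)$ pointwise. Lemma A.2(i) now gives $\|iT_1+T_2\|\lesssim\ell h^2$.

*Proof of Proposition 3.2.* The energy
$$\mathcal E=\tfrac12\|z\|^2+\langle\vartheta,\Pi\zeta\rangle+\tfrac12\operatorname{Re}\langle Qz,z\rangle$$
is comparable to $\|z\|^2$. By (6.4), (6.5) and the last bound, $\mathcal E'\le C\mathfrak rM_8^2$. The definition of $\nu$ gives
$$\int_{4/h}^t\mathfrak rM_8^2\,dt'\lesssim(\ell^{-1/2}+h^{1/4}\ell^2)M_8(t)^2 .$$
Together with (5.3) and (6.1), this yields $\|U^{(8)}(t)\|=o(1)M_8(t)$. The bootstrap (5.5) closes, and Lemma 5.2(b) gives the proposition. ∎

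## 7 The upper bound of the lifespan

We prove Proposition 3.3, and may assume $\tau_*<\infty$. Fix $\tau_3>\tau_*$. Suppose that, along a sequence $\epsilon\to0$, the solution is smooth for $\tau\le\tau_3$.

Choose $\tau_2\in(\tau_*,\tau_3)$ and $(p_*,y_*)$ with $1+\tau_2\mathcal F_q(p_*,y_*)<0$. Put $\tau_0=\tau_*/4$. For $\tau_0\le\tau\le\tau_3$ we have $\lambda\approx1$ if $\mu<1$, and $\lambda$ is a constant multiple of $\epsilon$ if $\mu=1$. In both cases $0\le d\lambda/ds\lesssim\lambda^2$, and $\delta\lambda^{-k}\to0$ uniformly for every $k$.

### 7.1 A partial Legendre transformation

Set
$$p=q-\tau\psi_q,\qquad\Phi(s,p,y)=\psi-\tfrac\tau2\psi_q^2.\tag{7.1}$$
Where $q\mapsto p$ is invertible, we have
$$\Phi_p=\psi_q,\qquad\Phi_y=\psi_y,\qquad\Phi_s=\psi_s+\tfrac\lambda2\psi_q^2,\qquad q=p+\tau\Phi_p,$$
$$J:=1+\tau\Phi_{pp}=(1-\tau\psi_{qq})^{-1}.$$
The chain rule gives
$$J\psi_{qq}=\Phi_{pp},\qquad J\psi_{qy}=\Phi_{py},\qquad J\psi_{qs}=\Phi_{ps}-\lambda\Phi_p\Phi_{pp}.$$
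It also shows that $J\psi_{AB}-J\Phi_{AB}$ is a polynomial in $\lambda,\tau,\Phi_p$ and $\partial\Phi_p$. Multiplying (2.3) by $J$, we obtain
$$\Phi_{sp}=\delta\big(\tfrac12JG^{AB}\Phi_{AB}+H\big).\tag{7.2}$$
Here $H$ is a smooth function of $(\delta,\lambda,\tau,p,\Phi,\partial\Phi,\partial\Phi_p)$. This equation is regular at $J=0$.

Put $\Phi^0=-\int_p^R\mathcal F\,dq$. Fix $\eta\in(0,\frac12)$ so small that
$$4\eta\tau_3^2(1+\sup|\mathcal F_{qq}|)\le1,\qquad\eta(R-p_*)<\tau_3-\tau_2.$$
Let $\varphi=\tau-\eta p$ and
$$\Delta_\varsigma=\{\tau\ge\tau_0,\ p\le R,\ \varphi\le\varsigma\},\qquad\varsigma_0:=2\tau_0-\eta R\ \le\ \varsigma\ \le\ \varsigma_1:=\tau_2-\eta p_* .$$
All these sets lie in $\tau<\tau_3$.

Call $\varsigma$ *admissible* if (7.1) maps an irrotational region adjacent to $q=R$ diffeomorphically onto $\Delta_\varsigma$, with $J>0$ and
$$\|\Phi-\Phi^0\|_{C^8(\Delta_\varsigma)}\le1.\tag{7.3}$$
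By Proposition 3.1, $\Phi\to\Phi^0$ in $C^{13}$ for $\tau_0\le\tau\le2\tau_0$ and bounded $p$. In particular, $\varsigma_0$ is admissible.

### 7.2 The energy estimate

**Lemma 7.1.** *If $\varsigma$ is admissible, then $\|\Phi-\Phi^0\|_{C^8(\Delta_\varsigma)}=o(1)$, uniformly in $\varsigma$.*

*Proof.* Let $f=\partial^\alpha\Phi$ with $|\alpha|\le12$. Differentiate (7.2). In each product at most one factor has more than eight derivatives. So (7.3) gives
$$\mathcal G^{ab}f_{ab}=O\Big(\delta\Big(1+\sum_{|\alpha'|\le13}|\partial^{\alpha'}\Phi|\Big)\Big),\qquad\mathcal G^{ab}\xi_a\xi_b=-2(L\cdot\xi)\xi_p+\delta JG^{AB}\xi_A\xi_B .$$
Here $L=\partial_s+\delta\,l^a\partial_a$, with coefficients $l^a$ bounded in $C^1$.

We use the multiplier $X=L-\eta\lambda\partial_p$ and the current
$$\mathcal Q^a=\mathcal G^{ab}f_b\,Xf-\tfrac12X^a\mathcal G^{bc}f_bf_c .$$
Note that $f_s=Lf+O(\delta|\partial f|)$. The terms $\lambda\,Lf\,f_p$ cancel in $\mathcal Q^a\partial_a\varphi$, which equals
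$$\eta(Lf)^2+\eta\lambda^2f_p^2+\tfrac12(1+\eta^2)\lambda\delta Jf_y^2+o(1)\big((Lf)^2+\lambda^2f_p^2+\lambda\delta Jf_y^2\big).$$
Hence
$$\mathcal Q^a\partial_a\varphi\ge\tfrac\eta2\big((Lf)^2+\lambda^2f_p^2+\lambda\delta Jf_y^2\big).\tag{7.4}$$

Put $\mathfrak e=\sum_{|\alpha|\le12}\big((Lf)^2+\lambda^2f_p^2+\lambda\delta f_y^2\big)$. This expression has no factor $J$. We have
$$\partial_a\mathcal Q^a=\big(\mathcal G^{ab}f_{ab}+\partial_a\mathcal G^{ab}f_b\big)Xf+\mathcal G^{ab}f_b\,\partial_aX^cf_c-\tfrac12\big(\partial_aX^a\,\mathcal G^{bc}+X\mathcal G^{bc}\big)f_bf_c .$$
The only first derivative of $X$ or $\mathcal G$ that is not $O(\delta)$ is $\partial_sX^p$, which contributes $O(\lambda^2f_p^2)$. The only multiple of $f_y^2$ that is not $O(\delta^2)f_y^2$ is $\frac12X(\delta J)f_y^2$. Since $\delta\lambda^{-k}\to0$, it follows that
$$\partial_a\mathcal Q^a\le C\lambda^2f_p^2+\tfrac12X(\delta J)f_y^2+o(1)\mathfrak e+C\delta .$$

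By (7.2), $\Phi_{pps}=O(\delta)$. Hence $XJ=\lambda(J-1)/\tau-\eta\lambda J_p+O(\delta)$. Using $J>0$, $d\delta/ds<0$ and the choice of $\eta$, we get
$$X(\delta J)\le\lambda\delta\Big(\frac J{\tau_0}-\frac1{2\tau_3}\Big).\tag{7.5}$$
The negative term in (7.5) controls $\lambda\delta f_y^2$ where $J$ is small, and (7.4) controls it elsewhere. Thus, for a large constant $K$ and some $c_0>0$,
$$\sum_{|\alpha|\le12}\partial_a\big(e^{-K\varphi}\mathcal Q^a\big)\le e^{-K\varphi}(-c_0\mathfrak e+C\delta).$$

Integrate over $\Delta_\varsigma$. The flux through $\varphi=\varsigma$ is nonnegative by (7.4). The flux through $p=R$ vanishes, and the flux through $\tau=\tau_0$ is $O(1)$. Hence $\int_{\Delta_\varsigma}\mathfrak e\lesssim1$.

This bounds $\Phi_p$ in $H^{12}(\Delta_\varsigma)$ by $C\lambda^{-1}$. Since $\Phi=-\int_p^R\Phi_p\,dp$, the same bound holds for $\Phi$. In the variables $(\tau,p,y)$ the sets $\Delta_\varsigma$ have a fixed shape and comparable sizes. So Sobolev's inequality gives $\|\Phi\|_{C^{10}}\lesssim\lambda^{-k}$ for some $k$.

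By (7.2), all derivatives of $\Phi_{sp}$ up to order $8$ are then $O(\delta\lambda^{-k'})$ for some $k'$. Integrate in $s$ from $\tau=\tau_0$, and then in $p$ from $p=R$. This proves the lemma. ∎

*Proof of Proposition 3.3.* On an admissible region, $\partial p/\partial q=1/J$ is bounded below by (7.3), and $\psi$ is smooth by assumption. By the inverse function theorem, the set of admissible $\varsigma$ is closed, and the transformation extends slightly beyond $\Delta_\varsigma$.

Along particle paths $dq/dt=-1+o(1)$, so $J\,dp/dt=-1+o(1)$ and $\varphi$ increases strictly. Tracing paths backward shows that the slightly larger region is again irrotational. By Lemma 7.1, (7.3) persists there. So the admissible set is also open in $[\varsigma_0,\varsigma_1]$, and $\varsigma_1$ is admissible.

At the point of $\Delta_{\varsigma_1}$ with $(\tau,p,y)=(\tau_2,p_*,y_*)$, Lemma 7.1 gives
$$J=1+\tau_2\mathcal F_q(p_*,y_*)+o(1)<0 .$$
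This contradicts $J>0$. ∎

## A Useful lemmas

Let $\Lambda=|\nabla|$ and $\mathbf R=\nabla\Lambda^{-1}$. The symbol of $\mathbf R$ is $i\hat\xi$, where $\hat\xi=\xi/|\xi|$. Operator norms are taken on $L^2(\mathbb R^2)$. All functions are smooth with bounded derivatives, but only the displayed norms enter the estimates.

**Lemma A.1.**

*(a) (Coifman–Rochberg–Weiss [7]) $\|[\mathbf R_j,B]\|\lesssim\|B\|_{BMO}$.*

*(b) (Cohen [6]) Let $k$ be smooth away from $0$, even, and homogeneous of degree $-3$. Then the principal value operator with kernel*
$$k(x-x')\big(g(x)-g(x')-\nabla g(x')\cdot(x-x')\big)$$
*has norm $\lesssim\|\nabla g\|_{BMO}$.*

The multipliers $m=|\xi|$ and $m=\xi_j\xi_k/|\xi|$ have kernels as in (b). So (a) and (b) give
$$\big\|[m(-i\nabla),g]+i\,\partial_lg\,(\partial_lm)(-i\nabla)\big\|\lesssim\|\nabla g\|_{BMO}.$$
In particular, we recover Calderón's estimates
$$\|[\Lambda,g]\|+\|[\mathbf R^\alpha,g]\Lambda\|+\|\Lambda[\mathbf R^\alpha,g]\|\lesssim\|\nabla g\|_{L^\infty}.\tag{A.1}$$

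Put
$$\|B\|_*=\|B\|_{BMO}+\sup_x\int_{|x'-x|\le1}|B|\,dx'.$$
The averages of $B$ on small balls grow at most logarithmically. Hence $\|gB\|_*\lesssim\|g\|_{C^{1/2}}\|B\|_*$ (see [20]), where the $C^{1/2}$ norm includes the supremum.

A *word* is a composition of operators $\mathbf R_j$ and multiplications by functions. Its *symbol* is the product of these functions and the factors $i\hat\xi_j$. Its *size* is the product of the norms of the functions, where one designated function is measured in $\|\cdot\|_*$ and the others in $C^{1/2}$.

We write $T\simeq_mp$ if $T$ is a finite sum of words of size $O(m)$ with total symbol $p(x,\hat\xi)$, plus an operator of norm $O(m)$. Taking adjoints conjugates the symbol. Composing with a word all of whose functions are measured in $C^{1/2}$ multiplies both the symbols and the sizes.

Since $[D,\mathbf R_j]=[u_k,\partial_k\mathbf R_j]+\mathbf R_j\operatorname{div}u$, Lemma A.1 gives
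$$[D,\mathbf R_j]\simeq_{\|A\|_*}-(A^T\xi)\cdot\nabla_\xi(i\hat\xi_j),\tag{A.2}$$
and each word here is an entry of $A$ times a product of Riesz transforms.

**Lemma A.2.**

*(i) If $T\simeq_mp$, then $\|T\|\lesssim m+\sup|p|$.*

*(ii) Let $T$ be a word with a single function $g$ and symbol $p$. Then*
$$[D,T]\simeq_m\big(D-(A^T\xi)\cdot\nabla_\xi\big)p,\qquad m=\|Dg\|_{L^\infty}+\|A\|_*\|g\|_{C^{1/2}}.$$

*(iii) Let $T=g\mathbf R^\alpha$ have symbol $p$, and let $\|c\|_{C^{1/2}}\lesssim1$. Then*
$$i[c\Lambda,T]\simeq_mc\,\hat\xi\cdot\nabla_xp,\qquad m=\|\nabla g\|_*+\|\nabla c\|_{L^\infty}\|g\|_{L^\infty}.$$

*Proof.* (i) By Lemma A.1(a), the designated function $B$ can be moved anywhere in a word with an error $O(m)$. The identity
$$[\mathbf R_j,g]B=[\mathbf R_j,gB]-g[\mathbf R_j,B]$$
then shows that all factors commute modulo $O(m)$. Hence $T=\sum_kp_k(x)E_k+O(m)$, with a finite sum. Here $E_k$ is the unitary multiplier with symbol $(\hat\xi_1+i\hat\xi_2)^k$, $k\in\mathbb Z$, and $p_k(x)$ is the $k$-th Fourier coefficient of $p(x,\cdot)$. Finally, $|p_k|\le\sup|p|$.

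(ii) This follows from (A.2) and the Leibniz rule.

(iii) Write $[c\Lambda,T]=c[\Lambda,g]\mathbf R^\alpha+g[c,\mathbf R^\alpha]\Lambda$, and use Lemma A.1 and (A.1). ∎
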